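\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Test}{Test}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\title{Black Box Absolute Reconstruction\\ for Sums of Products of Linear Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reconstruction of depth-3 arithmetic circuits of bounded top fan-in. An integer polynomial $f$ in $n$ variables is given by a black box, with the promise that it is a sum of $k$ products, each of at most $d$ complex affine forms. We give an algorithm that finds a small circuit for $f$. It has the following features.
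\begin{itemize}
\item For every fixed $k$ it is deterministic and runs in polynomial time in the bit model. It makes no genericity, multilinearity or squarefreeness assumption. The best previous algorithm for general $k$, due to Saraf, Shringi and Varadarajan, is randomized and takes quasi-polynomial time.
\item As in that work, the output is a generalized depth-3 circuit of top fan-in at most $k$. It expands into an ordinary depth-3 circuit of polynomial size.
\item If any two of the products differ in sufficiently many linearly independent factors (a number depending only on $k$), the algorithm returns the products themselves.
\end{itemize}
The main ingredient is a strengthening of the rank bounds for depth-3 identities. Products that are far apart remain linearly independent when the coefficients are arbitrary sums of fractions $1/(\ell_1\cdots\ell_m)$, with $m$ bounded. We prove this by counting the linear factors of a Hessian minor, without any Sylvester--Gallai theorem.
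\end{abstract}

\section{Introduction}

A reconstruction algorithm queries a polynomial that has a small circuit of some type, and must write down a small circuit for it. Following Koiran and Skomra~\cite{KoSk} and Koiran and Saha~\cite{KoSa}, we speak of \emph{absolute} reconstruction when the input has rational coefficients but the circuit may use complex constants. In the bit model this adds a difficulty of its own, since the constants of the circuit may generate a number field of exponential degree. Those two papers give polynomial time algorithms for recognizing sums of powers of linearly independent linear forms. Here we treat sums of a bounded number of arbitrary products of linear forms, in the worst case.

\subsection{Sums of products of linear forms}

An \emph{affine form} is a complex polynomial $\ell$ of degree exactly $1$. We write $\bar\ell$ for its linear part. A \emph{product} is a nonzero constant multiplied by zero or more affine forms. A $\Sigma\Pi\Sigma(k)$ circuit of degree $d$ is an expression
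\[
f=P_1+\cdots+P_q,\qquad q\le k,
\]
where the $P_i$ are products of degree at most $d$.

A quotient of two products can be written $u=\gamma\prod_\ell \ell^{\mu(\ell)}$, with pairwise non-proportional forms $\ell$ and nonzero integers $\mu(\ell)$. These forms, or their hyperplanes, make up the \emph{support} of $u$. We denote by $\rk(u)$ the dimension of the span of their linear parts.

When $\rk(P_i/P_j)$ is small, $f$ need not determine the gates or even their number. For instance $x^d+y^d$ is a sum of two products, and it is also a single product. Karnin and Shpilka~\cite{KS09} therefore allow gates of the following kind in the output.

\begin{definition}
A nonzero polynomial is \emph{$s$-simple} if it equals $hP$, where $P$ is a product and $h$ is a polynomial in at most $s$ linear forms. A sum of at most $k$ such polynomials is a \emph{generalized} $\Sigma\Pi\Sigma(k)$ circuit.
\end{definition}

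The $0$-simple polynomials are the products. An $s$-simple polynomial of degree $d$ is a sum of at most $(d+1)^s$ products.

\subsection{Earlier algorithms}

Over a finite field, Shpilka~\cite{Shp} treated $k=2$ and Karnin and Shpilka~\cite{KS09} treated every constant $k$. Their running times are quasi-polynomial in the circuit size and in the size of the field. Sinha gave randomized algorithms for $k=2$, over the reals~\cite{Sin16} and over large finite fields~\cite{Sin22}. Saraf and Shringi~\cite{SS25} handled $k=3$ in quasi-polynomial time. Saraf, Shringi and Varadarajan~\cite{SSV} then obtained a randomized quasi-polynomial time algorithm for every constant $k$, over $\mathbb R$, $\C$ and large finite fields, with a generalized circuit as output. This is the closest earlier result. Polynomial time was known for multilinear circuits~\cite{BSV} and for non-degenerate ones~\cite{KaSa}. To our knowledge it was open for general circuits already for $k=3$.

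A natural approach is to restrict $f$ to subspaces on which all gates but one vanish, and to assemble the surviving gate from its restrictions. The next example shows one obstacle. Let $P$ and $P'$ be the products of the forms $x_0+\sum_{i\in S}x_i$ over the even and the odd subsets $S\subseteq\{1,\dots,m\}$ respectively. They have degree $d=2^{m-1}$ and $\rk(P/P')=m+1$. Yet they agree on each hyperplane $x_i=0$ with $i\ge1$. So $\log d$ independent restrictions may fail to determine a product, and one restriction may cause two distant gates to cancel.

\subsection{Connection to sums of powers}

The algorithms of~\cite{Kay11,KoSk,KoSa} allow up to $n$ gates, each a power of a single form, and they require linear independence. That line of work now reaches overcomplete tensor decompositions~\cite{KMW,Siv} and sums of high powers of nonlinear polynomials~\cite{KST}. We bound the number of gates, and put no restriction on the forms inside them. The two settings are incomparable: on a sum of $k$ powers our algorithm may simply return a polynomial in boundedly many linear forms.

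\subsection{Results and methods}

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $s\ge0$ there are a constant $N$ and a deterministic algorithm with the following property. The input is $n$, $d$ and a black box for a polynomial $f\in\Z[x_1,\dots,x_n]$ which is a sum of at most $k$ $s$-simple complex polynomials of degree at most $d$. The output is an expression of $f$ as a sum of at most $k$ $N$-simple polynomials of degree at most $d$. The number of bit operations is polynomial in $n$, $d$ and the maximal bit size of a coefficient of $f$.
\end{theorem}

The case $s=0$ is that of $\Sigma\Pi\Sigma(k)$ circuits. Expanding the output gives an ordinary depth-3 circuit of polynomial size.

No splitting field is constructed. Each output term $hP$ is defined over a number field $F$ of degree at most $k!$. The polynomial $h$ is given densely in $N$ linear forms. The factors of $P$ are listed by conjugacy classes over $F$, each class by its multiplicity and one representative over an extension of degree at most $d$.

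\begin{theorem}\label{thm:exact}
For every $k$ there is a constant $\kappa(k)$ with the following property. Suppose that the input is a sum of $q\le k$ products $P_i$ of degree at most $d$, and that $\rk(P_i/P_j)\ge\kappa(k)$ for $i\ne j$. Then this is the unique expression of $f$ as a sum of at most $q$ products, and the algorithm of Theorem~\ref{thm:main} with $s=0$ returns it.
\end{theorem}

Let $\cR_m$ be the linear span of all fractions $1/(\ell_1\cdots\ell_j)$ with $0\le j\le m$, where the $\ell_i$ are arbitrary affine forms. Both theorems rest on the following statement.

\begin{theorem}\label{thm:indepintro}
For all $k$ and $m$ there is a constant $R$ with the following property. If $P_1,\dots,P_k$ are products with $\rk(P_i/P_j)\ge R$ for $i\ne j$, and $\sum_i\rho_iP_i=0$ with $\rho_i\in\cR_m$, then all the $\rho_i$ are zero.
\end{theorem}

For $m=0$ this is a form of the known rank bounds for depth-3 identities~\cite{DS,KaSar,SaSe}. For $m\ge1$ there is no bound on the number of fractions in $\rho_i$, so the identity has unbounded top fan-in.

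Three limitations should be noted. The exponent of the running time grows very fast with $k$. The proofs are for characteristic zero, whereas~\cite{SSV} also covers finite fields. Outside the setting of Theorem~\ref{thm:exact} we do not find an ordinary circuit with exactly $k$ gates.

\paragraph{Methods.} We first reduce to a bounded number of variables, where quantifier elimination takes polynomial time. Suppose that $f$ is a sum of $p+1$ distant products, and that sums of $p$ products can already be handled. There are two steps.
\begin{enumerate}
\item We find the affine forms. On a hyperplane belonging to a gate, $f$ becomes a sum of at most $p$ products. We show that this happens on only finitely many hyperplanes. We list them by applying the algorithm for $p$ gates to a hyperplane with indeterminate coefficients.
\item We find the gates. We compute all differential operators of bounded order that annihilate $f$ and have coefficients in $\cR_m$, with poles on the listed hyperplanes. By Theorem~\ref{thm:indepintro} they annihilate each gate, and their common solutions are exactly the linear combinations of the gates.
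\end{enumerate}
Thus we never assemble a gate from its restrictions to special subspaces, and we never guess a multiplicity.

Several ideas are borrowed. Killing gates by restriction and clustering them by rank come from~\cite{Shp,KS09}. Kayal~\cite{Kay11} finds linear forms as factors of a Hessian determinant. Our Lemma~\ref{lem:count} is inspired by an argument of Pereira and Yuzvinsky~\cite{PY}, in which invariant hyperplanes of a foliation divide a Jacobian determinant to high order. Annihilating operators are used for reconstruction in~\cite{GKP,KST}, and logarithmic derivatives are used for bounded top fan-in circuits in~\cite{DDS}.

\subsection{Organization of the paper}

Section~\ref{sec:indep} proves Theorem~\ref{thm:indepintro} and a uniqueness lemma. Section~\ref{sec:dense} gives the algorithm for a bounded number of variables. Section~\ref{sec:recon} lifts it to $n$ variables and proves Theorems~\ref{thm:main} and~\ref{thm:exact}. Appendix~\ref{app} contains the complexity analysis of the elimination steps.

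\subsection{Notations}

A property holds for \emph{generic} $x$ if it holds on a nonempty Zariski open set. If $V$ is a space of linear forms, $\C[V]$ is the algebra it generates and $V^\perp$ is its common kernel. The rank of an affine map is the rank of its linear part.

Let $u\neq 0$ be a rational function and let $H=\{y=0\}$ be an affine hyperplane. We write $\ord_Hu$ for the order of vanishing of $u$ along $H$. The \emph{leading coefficient} $u^H$ is the restriction of $u/y^{\ord_Hu}$ to $H$. It is a nonzero rational function on $H$.

We use the fact that dense polynomials in a bounded number of variables over a number field can be factored in deterministic polynomial time, both over that field~\cite{Len} and absolutely~\cite{Kal}. An absolute factor is given over an extension of degree at most the degree of the polynomial.

\section{Independence of distant products}\label{sec:indep}

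For a nonzero rational function $u$, let $\delta(u)$ be the generic rank of the Hessian matrix of $\log u$. We call $\delta(C/C')$ the \emph{distance} between two nonzero polynomials $C$ and $C'$. This section proves the following theorem. It is equivalent to Theorem~\ref{thm:indepintro} by Lemma~\ref{lem:hess}.

\begin{theorem}\label{thm:indep}
For all $k,m$ there is a constant $I(k,m)$ with the following property. If $P_1,\dots,P_q$ are $q\le k$ products at pairwise distance at least $I(k,m)$, and $\sum_c\rho_cP_c=0$ with $\rho_c\in\cR_m$, then all the $\rho_c$ are zero.
\end{theorem}

\subsection{The Hessian distance}

Call a point \emph{regular} for $u$ if $u$ is defined and nonzero there and the Hessian of $\log u$ has rank $\delta(u)$ there. The regular points form a nonempty Zariski open set. The following facts are immediate from the chain rule.
\begin{enumerate}
\item[(H1)] We have $\delta(uu')\le\delta(u)+\delta(u')$ and $\delta(1/u)=\delta(u)$. If $u$ is a function of $v$ linear forms, then $\delta(u)\le v$.
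\item[(H2)] Let $\eta$ be an affine map such that $u\circ\eta$ is defined and nonzero. Then $\delta(u\circ\eta)$ depends only on the image of $\eta$, and it is at most $\delta(u)$. If the image has codimension at most $v$ and contains a regular point, then $\delta(u\circ\eta)\ge\delta(u)-2v$.
\end{enumerate}
For a quotient of products $u=\gamma\prod\ell^{\mu(\ell)}$, the Hessian of $\log u$ is
\begin{equation}\label{eq:hess}
M(x)=-\sum_\ell\mu(\ell)\,\frac{\bar\ell\,\bar\ell^{\,T}}{\ell(x)^2}.
\end{equation}

\begin{lemma}\label{lem:hess}
If $u$ is a quotient of products, then $\delta(u)\le\rk(u)\le2\delta(u)$.
\end{lemma}

\begin{proof}
The first inequality follows from~\eqref{eq:hess}. For the second, let $x$ be a regular point and let $K_x=\ker M(x)$. This is the tangent space to the fibre through $x$ of the gradient
\[
\varphi=\sum_\ell\mu(\ell)\,\bar\ell/\ell .
\]
It is classical that such fibres are open pieces of affine spaces (compare~\cite{GH}), and we recall the argument. Let $T$ be the third derivative of $\log u$, a symmetric trilinear form. Let $v,v'$ be local holomorphic vector fields with values in $K$. Differentiating $M(v,\cdot)=0$ in a direction $w$ gives
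\[
T(w,v,\cdot)+M(\partial_wv,\cdot)=0.
\]
Evaluating at $v'$ shows that $T(w,v,v')=0$ for all $w$. Taking $w=v'$ in the same identity then gives $M(\partial_{v'}v,\cdot)=0$. So $K_x$ is locally constant along the fibres. Hence $\varphi$ is constant on $\Lambda=x+K_x$.

Let $\ell$ be in the support. The linear forms vanishing on $K_x$ are those in $\im M(x)$. So if $\ell$ is constant on $\Lambda$, then
\begin{equation}\label{eq:alt1}
\bar\ell\in\im M(x).
\end{equation}
Otherwise $\bar\ell/\ell$ has a pole on $\Lambda$, which must be cancelled by another term of $\varphi$. Hence some other form $\ell'$ of the support is proportional to $\ell$ on $\Lambda$, and
\begin{equation}\label{eq:alt2}
\bar\ell/\ell(x)-\bar\ell'/\ell'(x)\in\im M(x).
\end{equation}

There are finitely many ways to assign to each $\ell$ either alternative~\eqref{eq:alt1} or a partner $\ell'$. One assignment is therefore valid on a Zariski dense set of regular points. The ratios $\ell/\ell'$ are nonconstant, so this set contains two points $x,x'$ at which each ratio takes different values. Then the left-hand sides of~\eqref{eq:alt2} at $x$ and $x'$ have $\bar\ell$ in their span. So every $\bar\ell$ lies in $\im M(x)+\im M(x')$.
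\end{proof}

The example in the introduction shows that the distance can collapse on a hyperplane. The next lemma says that such hyperplanes are rare compared with those of the support.

\begin{lemma}\label{lem:count}
Let $u$ be a quotient of products whose support has $\nu$ elements, and let $t\ge1$. At most $2\nu/t$ hyperplanes $H$ satisfy $\delta(u^H)\le\delta(u)-t-3$.
\end{lemma}

\begin{proof}
Put $r=\delta(u)$. We may assume $r\ge 4$. Choose a nonzero $r\times r$ minor $\Delta$ of $M$. By~\eqref{eq:hess} and the Cauchy--Binet formula, $\Delta$ is a linear combination of fractions $1/(\ell_1\cdots\ell_r)^2$ with distinct $\ell_i$ in the support. So
\[
D=\Delta\prod_\ell\ell^2
\]
is a nonzero polynomial of degree at most $2\nu$. It suffices to show that $y^t$ divides $D$ whenever $H=\{y=0\}$ satisfies the inequality.

Let $M'$ be the sum~\eqref{eq:hess} without the term of $y$, if there is one. It has no pole along $H$. At a generic point of $H$, the restriction of $M'$ to the directions of $H$ is the Hessian of $\log u^H$. So $M'$ has rank at most $\delta(u^H)+2\le r-t-1$ there. By the Smith normal form over the local ring of $H$, all minors of $M'$ of size $r-1$ or $r$ vanish along $H$ to order at least $t$.

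If $y$ is not in the support, then $M=M'$ and we are done. Otherwise $M-M'$ is $y^{-2}$ times a constant matrix of rank one. Then $\Delta$ is an $r\times r$ minor of $M'$ plus $y^{-2}$ times a linear combination of minors of size $r-1$. Hence $y^2\Delta$ vanishes along $H$ to order at least $t$, and so does $D$.
\end{proof}

\subsection{Proof of the independence theorem}

We pass to leading coefficients along a well chosen hyperplane. This can increase $m$, so we track a second parameter. Let $\cR_{m,w}\subseteq\cR_m$ be spanned by the fractions $1/(\ell_1\cdots\ell_j)$, $j\le m$, that involve at most $w$ distinct hyperplanes.

\begin{lemma}\label{lem:lead}
Let $0\ne\rho\in\cR_{m,w}$ and $e=\ord_H\rho$. If $e\ge0$, then $\rho^H\in\cR_{m+e,w}$. If $e<0$, then $w\ge1$ and $\rho^H\in\cR_{m,w-1}$.
\end{lemma}

\begin{proof}
Take affine coordinates $(y,x')$ with $H=\{y=0\}$. A form not proportional to $y$ can be written $\ell=\ell'(x')+cy$, where $\ell'$ is an affine form or a nonzero constant. Then
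\[
1/\ell=\sum_{i\ge0}(-cy)^i/\ell'^{\,i+1}.
\]
Consider a fraction $y^{-a}/(\ell_1\cdots\ell_{j-a})$ with no $\ell_i$ proportional to $y$. Its coefficient of $y^e$ is a linear combination of monomials of degree $j+e$ in the $1/\ell'_i$. If $e<0$, only the fractions with $a>0$ contribute. These have at most $w-1$ hyperplanes other than $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
We prove the following claim by induction on $k+W$. For all $k\ge1$, $W\ge0$ and $m\ge1$ there is $J(k,W,m)$ such that
\[
\sum_{c=1}^k\rho_cP_c\ne0
\]
whenever $0\ne\rho_c\in\cR_{m,w_c}$, $\sum_cw_c\le W$, and the products $P_c$ are at pairwise distance at least $J(k,W,m)$. The theorem follows by discarding the zero coefficients, since $\cR_0\subseteq\cR_1$ and $\cR_m=\cR_{m,m}$.

The case $k=1$ is trivial, so let $k\ge2$. Let $J'\ge0$ be the maximum of $J(k',W',m+2km)$ over the pairs $(k',W')\ne(k,W)$ with $k'\le k$ and $W'\le W$. Put
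\[
t=16k^3m,\qquad J(k,W,m)=J'+t+2,
\]
and suppose that $\sum_c\rho_cP_c=0$.

Let $\cS$ be the set of hyperplanes in the support of some $P_c/P_{c'}$. It is nonempty. Let $\cP$ be the set of hyperplanes along which some $\rho_c$ has a pole. Call $H$ \emph{merging} if $\delta(P_c^H/P_{c'}^H)<J'$ for some $c\ne c'$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:merge}
\#\{\text{merging hyperplanes}\}\le\binom k2\frac{2|\cS|}{t}\le\frac{|\cS|}{16km}.
\end{equation}
In lowest terms, the denominator of $\rho_c$ has degree at most $m|\cP|$. The numerator has no larger degree, because $\rho_c$ is a sum of fractions of degree at most $0$. Therefore
\begin{equation}\label{eq:zeros}
\sum_c\sum_H\max(\ord_H\rho_c,0)\le km|\cP|.
\end{equation}
We now choose a hyperplane $H$ that is not merging.

\emph{Case 1: $|\cP|\ge|\cS|/(4km)$.} By~\eqref{eq:merge}, at most $|\cP|/4$ hyperplanes are merging. By~\eqref{eq:zeros}, at most $|\cP|/2$ hyperplanes have $\ord_H\rho_c>2km$ for some $c$. We choose $H\in\cP$ of neither kind.

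\emph{Case 2: $|\cP|<|\cS|/(4km)$.} By~\eqref{eq:zeros}, at most $(km+1)|\cP|<|\cS|/2$ hyperplanes are a zero or a pole of some $\rho_c$. By~\eqref{eq:merge} we can choose $H\in\cS$ that is not one of these and is not merging.

Let $B$ be the set of indices $c$ that minimize $\ord_H(\rho_cP_c)$. Taking the leading coefficient of the identity gives
\[
\sum_{c\in B}\rho_c^HP_c^H=0\qquad\text{on }H.
\]
The $P_c^H$ are products at pairwise distance at least $J'$. By Lemma~\ref{lem:lead}, each $\rho_c^H$ is a nonzero element of $\cR_{m+2km,w_c}$.

If $|B|<k$, this contradicts the induction hypothesis. That always happens in Case~2, where $\ord_H(\rho_cP_c)=\ord_HP_c$ and these orders are not all equal. If $|B|=k$, we are in Case~1 and some $\rho_c$ has a pole along $H$. By Lemma~\ref{lem:lead} the corresponding $w_c$ drops by one, which again contradicts the induction hypothesis.
\end{proof}

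\subsection{Clustering and uniqueness}

\begin{definition}
An \emph{$(s,R)$-decomposition} of $f$ is an expression $f=C_1+\cdots+C_q$ whose terms are $s$-simple and at pairwise distance at least $R$. We allow $q=0$.
\end{definition}

The next lemma is the clustering argument of~\cite{KS09}, adapted to our distance.

\begin{lemma}\label{lem:cluster}
For all $k,s$ and every function $\theta:\mathbb N\to\mathbb N$ there is a constant $s^*$ with the following property. Let $C_1,\dots,C_q$ be $q\le k$ $s$-simple polynomials. There are a space $V$ of linear forms of dimension $v\le s^*$, a partition of the indices into classes, and a product $P_c$ for each class $c$, such that:
\begin{enumerate}
\item if $i$ is in class $c$, then $C_i\in\C[V]\cdot P_c$;
\item the nonzero class sums form a $(v,\theta(v))$-decomposition of $\sum_iC_i$.
\end{enumerate}
In particular, two polynomials of the same class are at distance at most $v$.
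\end{lemma}

\begin{proof}
Write $C_i=h_iP_i$. Start with singleton classes, and let $V$ be spanned by the at most $ks$ linear forms on which the $h_i$ depend.

Suppose that two classes satisfy $\delta(P_c/P_{c'})<\theta(v)+v$, where $v=\dim V$. Add to $V$ the linear parts of the support of $P_c/P_{c'}$, merge the two classes, and give the new class the product $\gcd(P_c,P_{c'})$. This preserves~(1). By Lemma~\ref{lem:hess} it raises $v$ by at most $2\theta(v)+2v$.

The process stops after fewer than $k$ steps, so $v$ stays bounded in terms of $k$, $s$ and $\theta$. When it stops, (2) and the last assertion follow from (H1).
\end{proof}

\begin{lemma}\label{lem:unique}
For all $k,s$ there is a constant $U(k,s)\ge1$ with the following property. Suppose that
\[
C_1+\cdots+C_q=C'_1+\cdots+C'_{q'},\qquad q,q'\le k,
\]
where all terms are $s$-simple and the $C_i$ are at pairwise distance at least $U(k,s)$. Then $q'\ge q$. If $q'=q$, the two lists agree up to order.
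\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cluster} to the at most $2k$ polynomials $C_i$ and $-C'_j$, with $\theta(v)=I(2k,0)+2v$. Put $U(k,s)=s^*+1$.

Restrict the nonzero class sums to $x+V^\perp$ for generic $x$. They become products, and by (H2) these are at pairwise distance at least $I(2k,0)$. Their sum is zero. By Theorem~\ref{thm:indep} there are therefore no such sums, that is, every class sums to zero.

A class contains at most one $C_i$, because distances within a class are at most $s^*$. Since it sums to zero, a class that contains some $C_i$ also contains some $-C'_j$. Both assertions follow.
\end{proof}

In particular, for $R\ge U(k,s)$ a polynomial has at most one $(s,R)$-decomposition with at most $k$ terms. If this decomposition has at least one term, the polynomial is nonzero.

\section{Algorithm for a bounded number of variables}\label{sec:dense}

In this section $N$ is a constant. The input is an integer $d$ in unary and a dense polynomial $f\in\Z[x_1,\dots,x_N]$ of degree at most $d$. The main result is as follows.

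\begin{theorem}\label{thm:dense}
For all $k,s$ there is a constant $R(k,s)\ge U(k,s)$, independent of $N$, with the following property. For each fixed $N$, one can decide in deterministic polynomial time whether $f$ has an $(s,R(k,s))$-decomposition with at most $k$ terms of degree at most $d$. If it exists, one can compute it within the same time bound. Its coefficients are algebraic numbers.
\end{theorem}

\subsection{The Algorithm}

Consider a subset of $\C^a$ that depends on the input, where $a$ is bounded by a constant. We call it \emph{effective} if we can compute in polynomial time a Boolean combination of equations, given by dense integer polynomials, that defines it. A first-order formula of bounded length built from effective sets defines an effective set. This remains true if the formula uses the quantifier ``for generic $x$'' (Lemma~\ref{lem:closure}).

The letters $\xi$ and $\eta$ denote affine maps $\C^N\to\C^N$, possibly singular. Each is described by $N(N+1)$ coordinates. All restrictions of $f$ to affine subspaces are represented by the polynomials $f\circ\xi$.

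\begin{definition}
A \emph{$p$-family with threshold $r$} is an effective set of tuples $(\xi,\lambda,x,w)$, where $\lambda$ is a vector of bounded length, $x\in\C^N$ and $w\in\C$, with two properties.
\begin{enumerate}
\item[(F1)] For each $(\xi,\lambda)$, the set of pairs $(x,w)$ is either empty or the graph of a product, which we denote by $P_{\xi,\lambda}$.
\item[(F2)] Suppose that $f\circ\xi$ is a sum of at most $p$ products of degree at most $d$, at pairwise distance at least $r$. Then each of these products equals $P_{\xi,\lambda}$ for some $\lambda$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:family}
For every $p\ge0$ there is a constant $r_p$, independent of $N$, such that a $p$-family with threshold $r_p$ exists.
\end{proposition}

The empty set is a $0$-family with $r_0=0$. Assume that we have a $p$-family. Let $s_p$ be the constant $s^*$ of Lemma~\ref{lem:cluster} for $p$ products and $\theta(v)=r_p+2v$. We define an effective predicate $\Test_p(\xi)$:
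\begin{quote}
For generic $x$, there is an affine map $\eta$ of rank at least $N-s_p$ with $\eta(0)=x$, such that $f\circ\xi\circ\eta$ is a sum of at most $p$ products of the form $P_{\xi\circ\eta,\lambda}$.
\end{quote}
An empty sum is allowed. Put $q=p+1$. For a set $\cA$ consisting of affine forms and the constant $1$, let $\cR_m(\cA)\subseteq\cR_m$ be the span of the fractions $1/(\ell_1\cdots\ell_m)$ with $\ell_i\in\cA$.

\begin{algo}[construction of a $(p+1)$-family]\label{alg:family}
Each step is carried out with $\xi$ as a parameter.
\begin{enumerate}
\item Let $X_\xi$ be the set of nonzero $a\in\C^N$ such that $\Test_p(\xi\circ\eta)$ holds for some $\eta$ with image $\{x: a\cdot x=1\}$.
\item Form a finite set $\cA_\xi$ of polynomials $1-a\cdot x$. It contains $1$, and whenever $X_\xi$ is finite it contains $1-a\cdot x$ for all $a\in X_\xi$.
\item Consider the operators $\sum_{|\alpha|\le q}\rho_\alpha\partial^\alpha$ with $\rho_\alpha\in\cR_{q^2}(\cA_\xi)$ that annihilate $f\circ\xi$. Let $\Sol_\xi$ be the space of polynomials of degree at most $d$ annihilated by all of them.
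\item For points $z_1,\dots,z_q$ and values $w_1,\dots,w_q$, form the set of pairs $(x,w)$ such that some $P\in\Sol_\xi$ satisfies $P(x)=w$ and $P(z_i)=w_i$ for all $i$. Keep this set if it is the graph of a product.
\item The new family at $\xi$ consists of the $p$-family at $\xi$, together with the products $P(x-\tau)$, where $\tau\in\C^N$ and $P$ is kept in step~4 for the map $x\mapsto\xi(x+\tau)$.
\end{enumerate}
\end{algo}

Lemma~\ref{lem:system} constructs $\cA_\xi$ and shows that the set formed in step~4 is effective. The condition for keeping it is first-order, for two reasons. If the set is the graph of a function, then this function is an element of $\Sol_\xi$. And a nonzero polynomial is a product if and only if each of its zeros lies on a hyperplane on which the polynomial vanishes identically.

In step~5, the parameter $\lambda$ consists of $\tau$, the $z_i$, the $w_i$, the parameter of the $p$-family, and one coordinate that selects between the two cases. So the new family is effective and satisfies (F1). The next three subsections prove (F2).

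\subsection{Analysis for positive inputs}

\begin{lemma}\label{lem:pos}
If $f\circ\xi$ is a sum of at most $p$ products of degree at most $d$, then $\Test_p(\xi)$ holds.
\end{lemma}

No assumption is made here on the distances between the products.

\begin{proof}
Apply Lemma~\ref{lem:cluster} with $\theta(v)=r_p+2v$. We obtain a space $V$ of dimension $v\le s_p$ and at most $p$ nonzero class sums $C_c\in\C[V]\cdot P_c$, at pairwise distance at least $r_p+2v$.

Let $x$ be a point where no $C_c$ vanishes and which is regular for all their quotients. Let $\eta$ have image $x+V^\perp$, with $\eta(0)=x$. The $C_c\circ\eta$ are products of degree at most $d$ whose sum is $f\circ\xi\circ\eta$. By (H2) they are at pairwise distance at least $r_p$. By (F2) they belong to the $p$-family.
\end{proof}

\subsection{Analysis for negative inputs}

\begin{lemma}\label{lem:neg}
If $f\circ\xi$ is a sum of $p+1$ products at pairwise distance at least $U(p+1,0)+2s_p$, then $\Test_p(\xi)$ fails.
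\end{lemma}

\begin{proof}
Let $x$ be a point where none of the products vanishes and which is regular for all their quotients. Let $\eta$ be any map of rank at least $N-s_p$ with $\eta(0)=x$. By (H2), $f\circ\xi\circ\eta$ is a sum of $p+1$ products at pairwise distance at least $U(p+1,0)$. By Lemma~\ref{lem:unique} it is not a sum of $p$ or fewer products.
\end{proof}

\subsection{Finding the forms and the products}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Recall that $q=p+1$, and put
\[
r_{p+1}=\max\bigl(r_p,\ U(q,0)+2s_p+3,\ I(q,q^2+q)\bigr).
\]
Sums of at most $p$ products are covered by the $p$-family. So let
\[
G=f\circ\xi=P_1+\cdots+P_q,
\]
where the products $P_c$ have degree at most $d$ and pairwise distance at least $r_{p+1}$. Because of the translation in step~5, we may assume that $P_c(0)\ne0$ for all $c$. Then every factor of every $P_c$ is proportional to a form $1-a\cdot x$.

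\emph{The set $\cA_\xi$ contains all these forms.} If $1-a\cdot x$ divides some $P_c$, then $G$ restricts on this hyperplane to a sum of at most $p$ products. So $a\in X_\xi$ by Lemma~\ref{lem:pos}.

On a hyperplane $H$ that belongs to no $P_c$, the polynomial $G$ restricts to the sum of the $q$ products $P_c^H$. By Lemma~\ref{lem:count} with $t=1$, for all but finitely many $H$ these are at pairwise distance at least $r_{p+1}-3$. The test then fails, by Lemma~\ref{lem:neg}. Hence $X_\xi$ is finite, and step~2 gives the assertion. By the product rule it follows that
\begin{equation}\label{eq:logder}
\partial^\alpha P_c/P_c\in\cR_{q}(\cA_\xi)\qquad\text{for }|\alpha|\le q.
\end{equation}

\emph{Each $P_c$ lies in $\Sol_\xi$.} Let $L$ be one of the operators of step~3. Then
\[
0=LG=\sum_c\frac{LP_c}{P_c}\,P_c,
\]
and $LP_c/P_c\in\cR_{q^2+q}$ by~\eqref{eq:logder}. Theorem~\ref{thm:indep} gives $LP_c=0$ for every $c$.

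\emph{The $P_c$ span $\Sol_\xi$.} For multi-indices $\alpha_0,\dots,\alpha_q$ of order at most $q$, consider the operator
\[
P\longmapsto\det\Bigl(\partial^{\alpha_i}P,\ \frac{\partial^{\alpha_i}P_1}{P_1},\ \dots,\ \frac{\partial^{\alpha_i}P_q}{P_q}\Bigr)_{0\le i\le q}.
\]
By~\eqref{eq:logder} its coefficients lie in $\cR_{q^2}(\cA_\xi)$. It annihilates each $P_c$, hence $G$, hence every $P\in\Sol_\xi$.

We now use the generalized Wronskian criterion (see~\cite{BD}). In characteristic zero, if polynomials $Q_0,\dots,Q_q$ are linearly independent, then $\det(\partial^{\alpha_i}Q_j)\ne0$ for some multi-indices with $|\alpha_i|\le i$. So $P,P_1,\dots,P_q$ are linearly dependent. The $P_c$ are independent by Theorem~\ref{thm:indep}, and therefore $P$ lies in their span.

Thus $\Sol_\xi$ has dimension $q$. There are points $z_1,\dots,z_q$ such that each element of $\Sol_\xi$ is determined by its values at these points. Taking $w_i=P_c(z_i)$ in step~4 yields the graph of $P_c$. This proves (F2).
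\end{proof}

\subsection{Recovering the decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Put $R=R(k,s)=\max(r_k,U(k,s))+2ks$. The case $f=0$ is trivial. We fix a $k$-family and try each $q$ from $1$ to $k$. Let $Y$ be the set of pairs $(x,w)$ for which there are $\lambda_1,\dots,\lambda_q$ and a map $\eta$ of rank at least $N-ks$ such that
\[
\eta(0)=x,\qquad f\circ\eta=\sum_{c=1}^qP_{\eta,\lambda_c},\qquad w=P_{\eta,\lambda_1}(0).
\]
This set is effective.

Suppose that $f=C_1+\cdots+C_q$ is an $(s,R)$-decomposition with terms $C_c=h_cP_c$ of degree at most $d$. Let $x$ be a point where no $C_c$ vanishes and which is regular for all their quotients. We claim that the fibre of $Y$ over $x$ is $\{C_1(x),\dots,C_q(x)\}$.

Let $\eta$ be any map of rank at least $N-ks$ with $\eta(0)=x$. The $C_c\circ\eta$ are $s$-simple, and by (H2) they are at pairwise distance at least $\max(r_k,U(k,s))$. By Lemma~\ref{lem:unique}, any $q$ products with sum $f\circ\eta$ are the $C_c\circ\eta$ in some order. This gives one inclusion. For the other, let $V$ be spanned by the at most $ks$ linear forms on which the $h_c$ depend, and let $\eta$ have image $x+V^\perp$. The $C_c\circ\eta$ are then products, and (F2) applies. This proves the claim.

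Let $u(x,w)$ be the product of the nonzero polynomials occurring in the description of $Y$. For generic $x$, every point $w$ of the fibre is a root of $u(x,\cdot)$. Indeed, otherwise all non-roots would belong to the fibre, which is finite. Hence $w-C_c(x)$ divides $u$ for every $c$.

We factor $u$ absolutely and collect its factors of the form $w-C(x)$ with $\deg C\le d$. There are polynomially many, and each is defined over a number field of polynomial degree. We try all $q$-tuples of them, and test whether the tuple is an $(s,R)$-decomposition of $f$. Each test takes place in a number field of polynomial degree. A distance is the rank of an $N\times N$ matrix of rational functions. To test whether $C$ is $s$-simple, we remove its affine factors and check that the remaining factor $h$ satisfies $\operatorname{codim}\{z:\partial_zh=0\}\le s$.
\end{proof}

\section{Reconstruction Algorithm}\label{sec:recon}

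We return to a black box $f$ in $n$ variables, as in Theorem~\ref{thm:main}.

\subsection{Reducing the number of variables}

Let $\Gamma_\alpha^N:\C^N\to\C^n$ be the linear map with matrix $(\alpha^{ij})_{i\le n,\,j\le N}$. We say that it \emph{preserves} a space $V$ of linear forms if $\ell\mapsto\ell\circ\Gamma^N_\alpha$ is injective on $V$.

By a lemma of Gabizon and Raz~\cite{GR}, if $\dim V=r\le N$ then at most $nN^2$ values of $\alpha$ fail to preserve $V$. Here is the short proof. Identify $\sum a_ix_i$ with the polynomial $\sum a_iX^i$, and take a basis $u_1,\dots,u_r$ of $V$ with distinct degrees. By the rearrangement inequality, the expansion of $\det(u_l(\alpha^j))_{l,j\le r}$ has a unique term of highest degree in $\alpha$. So it is a nonzero polynomial of degree at most $nN^2$.

Every $v$-simple polynomial can be written $hP$, where $P$ is a product and $h$ has no affine factor. This $h$ still depends on at most $v$ linear forms, because the factors of an element of $\C[V]$ lie in $\C[V]$. We call $hP$ the \emph{reduced form}. Put
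\[
Q(N,k)=nN^2(k^2d^2+k^2+k)+1.
\]

\begin{lemma}\label{lem:project}
Let $R\ge1$ and $N\ge2R+6v$. Let $g=\sum_cC_c$ be a $(v,2R+6v)$-decomposition with at most $k$ terms of degree at most $d$. Let $C_c=h_cP_c$ be the reduced forms, with $h_c\in\C[V_c]$ and $\dim V_c\le v$. Then there is an integer $1\le\alpha\le Q(N,k)$ such that $\Gamma=\Gamma^N_\alpha$ has the following properties.
\begin{enumerate}
\item It preserves every $V_c$.
\item The distinct affine factors of the $P_c$ remain nonconstant and pairwise non-proportional after composition with $\Gamma$.
\item The $C_c\circ\Gamma$ form a $(v,R)$-decomposition of $g\circ\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H1) and Lemma~\ref{lem:hess}, $\rk(P_c/P_{c'})\ge2R+4v$ for $c\ne c'$. We require $\Gamma$ to preserve the following spaces:
\begin{itemize}
\item each $V_c$;
\item the span of $\bar\ell$ and $\bar\ell'$, for any two factors $\ell,\ell'$ of $\prod_cP_c$, equal or not;
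\item for each $c\ne c'$, the span of $2R+4v$ independent linear parts taken from the support of $P_c/P_{c'}$.
\end{itemize}
There are at most $k^2d^2+k^2+k$ such spaces, so some $\alpha$ in the given range preserves all of them. This gives (1) and (2).

By (2), no cancellation occurs in $(P_c/P_{c'})\circ\Gamma$, so this quotient still has $\rk\ge2R+4v$. By Lemma~\ref{lem:hess} it has $\delta\ge R+2v$. The $h_c\circ\Gamma$ are nonzero by~(1), and (3) follows from (H1).
\end{proof}

\begin{lemma}\label{lem:pit}
For all $k,s$ there is a constant $N'$ with the following property. If $g\ne0$ is a sum of at most $k$ $s$-simple polynomials of degree at most $d$, then $g\circ\Gamma^{N'}_\beta\ne0$ for some integer $1\le\beta\le Q(N',k)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cluster} with $\theta(v)=2U(k,v)+6v$, and let $N'=\max_{v\le s^*}\theta(v)$. By Lemma~\ref{lem:project}, some $g\circ\Gamma^{N'}_\beta$ has a $(v,U(k,v))$-decomposition with at least one term. It is nonzero by Lemma~\ref{lem:unique}.
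\end{proof}

\subsection{The Algorithm}

Let $\theta(v)=2R(k,v)+6v$, and let $s^*$ be the constant of Lemma~\ref{lem:cluster} for $k$, $s$ and $\theta$. Put $N=\max_{v\le s^*}\theta(v)$. Let $N'$ be the constant of Lemma~\ref{lem:pit} for $2k$ terms that are $\max(N,s)$-simple. We write $e_1,\dots,e_n$ for the standard basis of $\C^n$.

\begin{algo}[black box reconstruction]\label{alg:main}
For $v=0,\dots,s^*$ and, for each $v$, for $\alpha=1,\dots,Q(N,k)$, carry out the steps below with $\Gamma=\Gamma^N_\alpha$. If a step fails, go to the next pair $(v,\alpha)$.
\begin{enumerate}
\item Interpolate $f_0(y)=f(\Gamma y)$ and $f_j(y,t)=f(\Gamma y+te_j)$ for $j=1,\dots,n$.
\item Compute their $(v,R(k,v))$-decompositions $f_j=\sum_cC_{c,j}$ by Theorem~\ref{thm:dense}. Order the terms so that $C_{c,j}(y,0)=C_{c,0}(y)$.
\item For each $c$, compute the reduced forms and write them as
\[
C_{c,0}=h_{c,0}(y)\prod_a\ell_a(y)^{m_a},\qquad
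C_{c,j}=h_{c,j}(y,t)\prod_a\bigl(\ell_a(y)+b_{a,j}t\bigr)^{m_a}.
\]
Here the $\ell_a$ are pairwise non-proportional, and the first nonzero coefficient of each $\bar\ell_a$ is $1$.
\item For each $c$ and $j\geq 1$, find $z_j\in\C^N$ with $\partial_{z_j}h_{c,0}=\partial_th_{c,j}|_{t=0}$. Put
\[
\tilde C_c(x)=h_{c,0}\Bigl(\sum_jx_jz_j\Bigr)\prod_a\Bigl(\ell_a(0)+\sum_jb_{a,j}x_j\Bigr)^{m_a}.
\]
\item If $(f-\sum_c\tilde C_c)\circ\Gamma^{N'}_\beta=0$ for $\beta=1,\dots,Q(N',2k)$, output the nonzero $\tilde C_c$ and stop.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Any output is correct.} The nonzero $\tilde C_c$ are $N$-simple and have degree at most $d$. If step~5 succeeds, their sum is $f$ by Lemma~\ref{lem:pit}.

\emph{Some pair $(v,\alpha)$ succeeds.} By Lemma~\ref{lem:cluster}, for some $v\le s^*$ there is a $(v,\theta(v))$-decomposition $f=\sum_cC_c$ with at most $k$ terms of degree at most $d$. Take $\alpha$ as in Lemma~\ref{lem:project}, with $R=R(k,v)$.

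The $C_c(\Gamma y)$ form a $(v,R)$-decomposition of $f_0$. The $C_c(\Gamma y+te_j)$ form a $(v,R)$-decomposition of $f_j$, because by (H2) setting $t=0$ cannot increase distances. By uniqueness, these are the decompositions found in step~2. The terms of $f_0$ are distinct, so the ordering is unambiguous.

Let $C_c=h\prod_aL_a^{m_a}$ be the reduced form, with $h\in\C[V_c]$. Since $\Gamma$ preserves $V_c$, the polynomials $h(\Gamma y)$ and $h(\Gamma y+te_j)$ are obtained from $h$ by substituting independent linear forms for a basis of $V_c$. So they have no affine factor. Together with Lemma~\ref{lem:project}(2), this shows that step~3 succeeds. After scaling the $L_a$ and $h$, we have
\[
\ell_a=L_a\circ\Gamma,\qquad b_{a,j}=\bar L_a(e_j),\qquad h_{c,0}=h\circ\Gamma,\qquad h_{c,j}=h(\Gamma y+te_j).
\]
In particular $L_a(x)=\ell_a(0)+\sum_jb_{a,j}x_j$.

Again because $\Gamma$ preserves $V_c$, there are vectors $z_j^*$ with $\Gamma z_j^*-e_j\in V_c^\perp$. They solve the equations of step~4, and $h(x)=h_{c,0}(\sum_jx_jz^*_j)$. Any other solution $z_j$ differs from $z_j^*$ by a direction along which $h_{c,0}$ is constant. Hence $\tilde C_c=C_c$, and step~5 succeeds.

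\emph{Running time.} There are polynomially many pairs $(v,\alpha)$. All interpolated polynomials have a bounded number of variables, degree at most $d$, and integer coefficients of polynomial bit size. It remains to control the number fields, for every pair $(v,\alpha)$.

By uniqueness, an automorphism of $\overline\Q$ permutes the terms of each decomposition in step~2, and it does so compatibly with the restriction $t=0$. So the coefficients of the $C_{c,0}$ generate a field $F$ of degree at most $k!$, and all the $C_{c,j}$ are defined over $F$.

If step~3 succeeds, the automorphisms fixing $F$ permute the $\ell_a$, and $b_{a,j}$ is determined by $\ell_a$. So $b_{a,j}$ lies in the field generated over $F$ by the coefficients of $\ell_a$, which has degree at most $d$ over $F$. We handle one $\ell_a$ from each conjugacy class. The $h_{c,j}$ are defined over $F$, and the $z_j$ are found by linear algebra over $F$. In step~5 the product over a conjugacy class is a norm, which we compute as a determinant over $F$ in $N'$ variables. Every step therefore takes polynomial time.
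\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take $\kappa(k)=4R(k,0)$. By Lemma~\ref{lem:hess} the $P_i$ form a $(0,\theta(0))$-decomposition of $f$. Uniqueness follows from Lemma~\ref{lem:unique}.

By the preceding proof, Algorithm~\ref{alg:main} stops during the round $v=0$, so its output consists of products. Their number is at most the number $q'$ of terms in the $(0,R(k,0))$-decomposition of $f_0$. Since $f_0$ is a sum of at most $q$ products, Lemma~\ref{lem:unique} gives $q'\le q$. By uniqueness, the output is $P_1,\dots,P_q$.
\end{proof}

\appendix
\section{Complexity analysis of the elimination steps}\label{app}

We use the theorem of Chistov and Grigoriev~\cite{CG} in the following form. Given a first-order formula over $\C$ with a bounded number of variables, whose atoms are equations given by dense integer polynomials, one can compute an equivalent quantifier-free formula in deterministic polynomial time.

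Section~\ref{sec:dense} applies this theorem and the two lemmas below a number of times that depends only on $k$, $s$ and $N$. The total running time is therefore polynomial.

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item A first-order formula of bounded length, built from effective sets, defines an effective set.
\item If $X$ is effective, so is $\{\xi:(\xi,x)\in X\text{ for generic }x\}$.
\item Consider a linear system of polynomial size whose entries are integer polynomials in a bounded number of parameters, computable in polynomial time. The set of parameter values for which it is solvable is effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the theorem just quoted. For (2), replace each equation $u(\xi,x)=0$ by the condition that all coefficients of $u$ with respect to $x$ vanish at $\xi$.

For (3), solvability is the equality of two ranks. So it suffices to describe the set where a matrix $A$ has a given rank. Let
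\[
A'=\begin{pmatrix}0&A\\A^T&0\end{pmatrix}
\]
have size $M$, and let $Z=\operatorname{diag}(1,z,\dots,z^{M-1})$, where $z$ is an indeterminate. By a theorem of Mulmuley~\cite{Mul}, the multiplicity of $0$ as a root of $\det(T\cdot\mathrm{Id}-ZA')$, viewed as a polynomial in $T$, equals $M-2\operatorname{rank}A$. This determinant has a bounded number of variables and polynomial degree, so it can be computed by interpolation. The rank at a given parameter value is read off from the vanishing of its coefficients with respect to $T$ and $z$.
\end{proof}

\begin{lemma}\label{lem:system}
Let $q$ be a constant, and let $X$ be an effective set of pairs $(\xi,a)$ with $a\in\C^N$. There are sets $\cA_\xi$ as in step~2 of Algorithm~\ref{alg:family} for which the following set is effective:
\[
\{(\xi,z_0,w_0,\dots,z_q,w_q):\ \exists P\in\Sol_\xi\text{ with }P(z_i)=w_i\text{ for all }i\}.
\]
\end{lemma}

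\begin{proof}
\emph{Construction of $\cA_\xi$.} For each coordinate of $a$, eliminate the other coordinates from $X$. This gives $N$ formulas whose atoms are polynomials in $\xi$ and one variable $T$. Let $u_1,\dots,u_M$ be the list consisting of the polynomial $T$ and of all truncations, with respect to $T$, of these atoms that have positive degree in $T$. Let $n_i$ be the degree of $u_i$ in $T$, and let $c_i(\xi)$ be its leading coefficient.

Let $Z_\xi$ be the set of all roots of those $u_i(\xi,\cdot)$ for which $c_i(\xi)\ne0$. Put
\[
\cA_\xi=\{1-a\cdot x:\ a\in Z_\xi^N\}.
\]
This set contains $1$, and its size is at most $S=(\sum_in_i)^N$.

All points outside $Z_\xi$ give the same truth values to all the atoms. So if one of the $N$ formulas defines a finite set at $\xi$, that set is contained in $Z_\xi$. Hence $X_\xi\subseteq Z_\xi^N$ whenever $X_\xi$ is finite.

\emph{Truncation.} Put $m=q^2$ and $D=d+mS$. Let $P$ have degree at most $d$ and let $\rho_\alpha\in\cR_m(\cA_\xi)$. Then $\sum_\alpha\rho_\alpha\partial^\alpha P$ is a polynomial of degree at most $D$ divided by $\prod_{\ell\in\cA_\xi}\ell^m$, and this denominator equals $1$ at the origin. So the sum is zero if and only if its Taylor coefficients at the origin vanish up to degree $D$.

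\emph{A spanning set without roots.} Let $\bar n=\max_i n_i$. For indices $i_1,\dots,i_{mN}$ and exponents $0\le\beta_j<n_{i_j}$, define
\[
g_{i,\beta}=\prod_{j}c_{i_j}(\xi)^{D+\bar n}\ \sum_{a}\frac{a^\beta}{\prod_{l=1}^m(1-a^{(l)}\cdot x)}.
\]
In the sum, $a=(a_1,\dots,a_{mN})$ is cut into $m$ vectors $a^{(l)}\in\C^N$, and $a_j$ ranges over the roots of $u_{i_j}(\xi,\cdot)$ counted with multiplicity. We set $g_{i,\beta}=0$ if some $c_{i_j}(\xi)$ vanishes. By Lagrange interpolation in each $a_j$, the $g_{i,\beta}$ span $\cR_m(\cA_\xi)$ for every $\xi$. There are polynomially many of them.

A Taylor coefficient of degree at most $D$ of the sum over $a$ is an integer combination of products $\prod_j\pi_j$. Here $\pi_j$ is a power sum, of order less than $D+\bar n$, of the roots of $u_{i_j}$. By Newton's identities, $c_{i_j}^{D+\bar n}\pi_j$ is an integer polynomial in $\xi$ that is divisible by $c_{i_j}$. So these Taylor coefficients of $g_{i,\beta}$ are given by integer polynomials in $\xi$, and the formulas remain valid where some $c_{i_j}$ vanishes. They can be computed in polynomial time.

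\emph{The linear system.} Let $B(P)$ be the matrix whose columns are the Taylor expansions up to degree $D$ of the functions $g_{i,\beta}\,\partial^\alpha P$, for $|\alpha|\le q$. It is linear in $P$, with coefficients polynomial in $\xi$. By the truncation step, $\ker B(P)$ describes the operators with coefficients in $\cR_m(\cA_\xi)$ and order at most $q$ that annihilate $P$. Therefore
\begin{align*}
P\in\Sol_\xi&\iff\ker B(f\circ\xi)\subseteq\ker B(P)\\
&\iff B(P)=Y\,B(f\circ\xi)\ \text{ for some matrix }Y.
\end{align*}
Together with the equations $P(z_i)=w_i$, this is a linear system of polynomial size in the coefficients of $P$ and the entries of $Y$. Lemma~\ref{lem:closure}(3) completes the proof.
\end{proof}

\end{document}
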